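# Refined sheaf counting on local K3 surfaces and the Katz–Klemm–Pandharipande conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the Maulik–Thomas logarithm formula from integers to classes of Hodge structures. We compute the vanishing-cycle Hodge polynomials of all moduli spaces of stable pairs on $K3\times\mathbb C$ and on algebraic twistor families. With a natural choice of orientation, this proves Conjectures A, B and C of Katz–Klemm–Pandharipande in every curve class.

## 1. Introduction

Let $S$ be a complex projective K3 surface and $X=S\times\mathbb A^1$. Fix an effective class $\beta_0$. Let $T\to(\Delta,0)$ be a smooth projective family of K3 surfaces over a smooth curve, with central fibre $S$ and a volume form $\Omega$ on $T$. Assume:

$(\star)$ For every nonzero effective summand $\beta$ of $\beta_0$, the local Noether–Lefschetz locus of $\beta$ is the reduced point $0$.

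Let $P_n(T,\beta)$ be the projective moduli space of stable pairs on $T$ supported set-theoretically on $S$, with class $\beta$ and Euler characteristic $n$. Vanishing cycles define virtual classes in a Grothendieck ring of Hodge structures (§2). Put
$$Z_X=1+\sum_{\beta\neq0,\,n}[P_n(X,\beta)]^{\rm vir}q^nv^\beta,\qquad Z_T=1+\sum_{\beta\ne0,\,n}[P_n(T,\beta)]^{\rm vir}q^nv^\beta .$$
In identities involving $Z_T$ we set $v^\beta=0$ unless $\beta$ is a summand of $\beta_0$.

These classes require orientations. On $P_n(X,\beta)$ we use the cotangent orientation of [MT, §5]. We show that it extends uniquely over the degeneration of $T$ to $X$, and we use the resulting orientation on $P_n(T,\beta)$. The conjectures of [KKP] presuppose a canonical orientation, or independence of the choice, without specifying one. We make no claim about other orientations.

### Previous results

- Maulik and Thomas [MT] proved $\mathsf Z^{\rm red}_P(X)=-\log\chi(Z_X)$, where $\chi$ is the Euler characteristic specialisation. By [PT2, Corollary 4], this is equivalent to $\chi(Z_T)=\chi(Z_X)^{-1}$. These numerical series are determined by the KKV formula [PT2]; see also [To2].
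- Kawai and Yoshioka [KY] computed the Hodge polynomials for irreducible $\beta$. Katz, Klemm and Pandharipande [KKP] conjectured the virtual Poincaré series of $Z_T$ for all $\beta$.
- Thomas [Th] computed the $K$-theoretic refinement $\mathsf Z^{\rm red}(t)$ of $\mathsf Z_P^{\rm red}(X)$. He stated the agreement of the $K$-theoretic and vanishing-cycle refinements for local K3 surfaces as an expectation.
- Davison, Hennecart, Kinjo, Schiffmann and Vasserot [DHKSV], and independently Groechenig, Wyss and Ziegler, proved $\chi$-independence of BPS cohomology for one-dimensional sheaves on $S$. This concerns sheaves rather than pairs, and is one of our inputs.
- Zhao [Zh] proved a cohomological Gopakumar–Vafa/pairs correspondence for the local plane and quadric.

To my knowledge, neither $Z_X$ nor $Z_T$ was known in general beyond its Euler characteristic.

### New results

Put $\ell=-\mathbb L^{1/2}$ and $Q=-q$. The plethystic operations $\operatorname{Exp}$, $\operatorname{Log}$ and the Adams operations $\mathsf p_d$ treat $\ell,Q,v^\beta$ as line elements. Let $\mathsf E$ be the Hodge polynomial in $x,y$. We also write $\ell$ for $\mathsf E(\ell)=(xy)^{1/2}$.

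**Theorem A.** $\quad Z_T=\operatorname{Exp}\big(\mathbb L^{-1/2}\operatorname{Log}Z_X\big).$

Since $\chi(\mathbb L^{1/2})=-1$, this specialises to the main theorem of [MT].

Define $\Phi_h$ by $\Phi_h=0$ for $h<0$ and
$$\sum_{h\ge0}\Phi_hw^h=\frac{Q}{(1-\ell Q)(1-\ell^{-1}Q)}\prod_{m\ge1}\frac1{(1-w^m)^{18}(1-\frac xyw^m)(1-\frac yxw^m)\prod_{i,j=\pm1}(1-\ell^iQ^jw^m)}.\tag{1}$$
Put $\Phi=\sum_{\beta}\Phi_{\beta^2/2+1}v^\beta$, summed over nonzero effective classes.

**Theorem B.** $\quad\mathsf E(Z_X)=\operatorname{Exp}(\ell\,\Phi)\quad$ and $\quad\mathsf E(Z_T)=\operatorname{Exp}(-\Phi)$.

**Corollary C.** With the orientation above, Conjectures A, B and C of [KKP] hold. That is, the virtual Poincaré polynomials of the coefficients of $\log Z_T$ are independent of $T$, are invariant under deformations of $(S,\beta)$, and are given by the refined KKV product.

**Corollary D.** Let $Z_X(t)$ be $\mathsf E(Z_X)$ at $(x,y,\ell)=(t,1,t^{1/2})$. Then
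$$\mathsf Z^{\rm red}(t)=-\sum_{d\ge1}\frac{t^{1/2}-t^{-1/2}}{t^{d/2}-t^{-d/2}}\ \mathsf p_d\big(t^{-1/2}\operatorname{Log}Z_X(t)\big).$$

At $t=1$ the right side is $-\log\chi(Z_X)$.

Sections 3 and 4 compute $Z_X$. The use there of all line bundles $\mathcal O(k)$ on $S\times\mathbb P^1$ is Toda's idea [To2]. Sections 5–7 prove Theorem A, independently of that computation. The main new tool is Theorem 6.2, a degeneration formula for vanishing cycles, which are not deformation invariant in general.

## 2. Conventions and quoted results

**Coefficients.** For a variety $Z$, let $K(Z)$ be the Grothendieck group of mixed Hodge modules on $Z\times\mathbb A^1_a$, modulo pullbacks from $Z$. It is a ring under convolution in $a$. Hodge modules on $Z$ are placed at $a=0$. We write:

- $e^h$ for the constant sheaf on the graph of a function $h$;
- $\int$ for pushforward with compact supports;
- $\mathcal K_c$ for the rank one local system of $\sqrt c$, when $c$ is a unit.

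The ring $K=K(\mathrm{pt})$ is the Grothendieck $\lambda$-ring of exponential mixed Hodge structures [KS]. We put $\mathbb L^{1/2}=\int_{\mathbb A^1}e^{u^2}$, which agrees with the convention of [KKP]. Then $\ell$ is a line element, and
$$\int_{u\in\mathbb A^1}e^{cu^2}=\mathbb L^{1/2}\mathcal K_c.\tag2$$
By weights, $\mathbb L-1$ is not a zero divisor. Classes of stacks lie in the weight completion of $K$. We only apply $\mathsf E$ to the $\lambda$-subring $K'=K_0(\mathrm{MHS})[\ell]$.

**Vanishing cycles.** Let $\psi_\tau$ denote total nearby cycles, normalised so that its stalks compute the cohomology of Milnor fibres. For a function $f$ on a smooth variety $U$, put
$$\varphi_f=\psi_\tau(e^{f/\tau})=\psi_\tau(e^{f/\tau^2})\in K(U).\tag3$$
Both complexes are supported on $f^{-1}(0)\times\mathbb A^1_a$. There they are $\mathbb Q$ at $a=0$ and the nearby cycles of $f/a$ at $a\neq0$. So (3) is the usual monodromic vanishing cycle class, the Hodge realisation of the motivic one.

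An oriented d-critical locus $(P,\mathfrak s)$ has a vanishing cycle Hodge module $\varphi$ [J2, BBDJS]. In a critical chart $(U,f)$ its class is $\mathbb L^{-\dim U/2}\varepsilon_U\varphi_f$. Here $\varepsilon_U$ is the sign local system comparing the orientation with $K_U$. We put $[P]^{\rm vir}=\int_P\varphi$.

A shifted cotangent stack $T^*[-1]\mathcal Y$ is $(-1)$-shifted symplectic [Ca] and is oriented by $\det L_{\mathcal Y}$. Besides the Thom–Sebastiani theorem, we use two results.

**(DR) Dimensional reduction** [Da, Ki]. If $\mathcal Y$ is quasi-smooth, the pushforward with compact supports of $\varphi$ along $T^*[-1]\mathcal Y\to\mathcal Y$ has class $\mathbb L^{-\operatorname{vdim}\mathcal Y/2}$.

**(II) Integral identity** [De, Theorem 1.2]. Let $M$ be an oriented $(-1)$-shifted symplectic Artin stack, quasi-separated and locally of finite type, with affine stabilisers. Consider
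$$\operatorname{Grad}M\xleftarrow{\rm gr}\operatorname{Filt}M\xrightarrow{\rm ev}M.$$
Then $\mathrm{gr}_!\,\mathrm{ev}^*\varphi_M=\mathbb L^{\mathrm{Ind}/2}\varphi_{\operatorname{Grad}M}$, where $\mathrm{Ind}$ is the rank of the positive-weight part of the tangent complex. The stack $\operatorname{Grad}M$ is oriented by the orientation of $M$ tensored with $\det(L_M^{<0})^{-1}$.

## 3. Semistable sheaves on $S$

Fix a polarisation $H$. For a Mukai vector $\nu=(r,\beta,s)$ we have
$$\nu^2=\beta^2-2rs,\qquad \chi=r+s,\qquad \mathrm{ch}_2=s-r.$$
Put $\mathsf m^\nu=\rho^rQ^{s-r}v^\beta$, where $\rho$ is another line element. Put $h_d=(xy)^{-d}\mathsf E(\operatorname{Hilb}^dS)$, with $h_d=0$ for $d<0$.

For a class $\mathcal A$ of sheaves with moduli stacks $\mathcal A_\nu$, set
$$\mathsf a(\mathcal A)=\sum_\nu\mathbb L^{-\nu^2/2}[\mathcal A_\nu]\,\mathsf m^\nu.$$

**Proposition 3.1.** Let $\mathcal A$ consist of the Gieseker semistable sheaves with a fixed reduced Hilbert polynomial of positive degree. Then
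$$\mathsf E\,\mathsf a(\mathcal A)=\operatorname{Exp}\Big(\frac{\ell}{\ell-\ell^{-1}}\sum_\nu h_{\nu^2/2+1}\mathsf m^\nu\Big).$$
The sum is over the $\nu$ whose Hilbert polynomial is a positive multiple of the given one.

*Proof.* The $\nu$-coefficient of $\log\mathsf a(\mathcal A)$ is, up to normalisation, Joyce's invariant. It is independent of $H$, and invariant under autoequivalences preserving Bridgeland's component of stability conditions [J1], [To1, §§5–6]. These include tensoring by line bundles and the spherical twist in $\mathcal O_S$. So we may assume that $\nu=m\nu_0$, with $\nu_0$ primitive of positive rank, and that $H$ is generic for $\nu_0,\dots,m\nu_0$. Only these classes then enter the coefficient.

If $\nu_0^2<-2$, the stacks are empty. Otherwise, the structure and PBW theorems of [DHS] give the stated formula with $h_{j^2\nu_0^2/2+1}$ replaced by the Hodge polynomial of the BPS cohomology $\mathrm{BPS}_{j\nu_0}$. They also describe this cohomology in terms of the coarse moduli spaces $M(j\nu_0)$. With cohomology centred in degree and weight zero, the description is:

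- If $\nu_0^2=-2$, it is $\mathbb Q$ for $j=1$ and zero otherwise.
- If $\nu_0^2=0$, it is the cohomology of the K3 surface $M(\nu_0)$ for each $j$.
- If $\nu_0^2>0$, it is the degree $j$ part of the free Lie algebra on $\bigoplus_i IH^*(M(i\nu_0))$.

The first two cases give the claim.

In the third case, the locally trivial deformation class of $M(i\nu_0)$ depends only on $i$ and $\nu_0^2$ [PR]. In a locally trivial projective family, intersection cohomology forms a variation of Hodge structure. Hence $\mathsf E(\mathrm{BPS}_{j\nu_0})$ depends only on $j$ and $\nu_0^2$.

We may therefore compute it for $\nu_0=(0,H,1)$ on a K3 surface with Picard group $\mathbb ZH$. By [DHKSV, Theorem 1.2], the graded Hodge structure $\mathrm{BPS}_{(0,\beta,s)}$ is independent of $s$. So $\mathrm{BPS}_{(0,jH,j)}$ is the centred cohomology of $M(0,jH,1)$. This smooth variety is deformation equivalent to $\operatorname{Hilb}^{j^2H^2/2+1}S$ [Y]. ∎

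## 4. Stable pairs on $X$

### 4.1 Framed complexes

Let $\overline X=S\times\mathbb P^1$, with projection $p$ to $S$ and coordinate $z=z_1/z_0$. Let $\mathcal Y$ be the derived stack of triangles $A_0\xrightarrow{i}A_1\to\mathcal O_S$ of perfect complexes. Equivalently, it parametrises pairs $\mathcal O_S\to F=A_0[1]$.

Its tangent complex is $R\mathrm{Hom}(A_1,F)$. By Serre duality, a point of $M=T^*[-1]\mathcal Y$ is such a triangle together with a map $\xi:A_0\to A_1$. Beilinson's resolution
$$I=\operatorname{Cone}\big(z_1i-z_0\xi:\ p^*A_0(-1)\to p^*A_1\big)\tag4$$
identifies $M$ with the stack of perfect complexes $I$ on $\overline X$ with a framing $I|_{S\times\infty}\cong\mathcal O_S$.

The space $P_n(X,\beta)$ is open in $M$. This gives the oriented d-critical structure of [MT, §5].

We grade $M$ by $\rho^{\operatorname{rk}F}q^{\mathrm{ch}_2F}v^{c_1F}$. Since $R\Gamma(\mathcal O_{\overline X}(-1))=0$, each $\mathcal O(k)$ is an isolated reduced point without automorphisms. Its grading is $\rho^{-k}$.

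Similarly, $M'=T^*[-1]\mathrm{Perf}(S)$ parametrises compactly supported complexes $E$ on $X$. Sending $(I,E)$ to $I\oplus E[-1]$, with $E$ in weight $1$ or $-1$, makes $M\times M'$ an open and closed part of $\operatorname{Grad}M$. The Liouville form restricts to the sum of the Liouville forms. Also
$$\det L_M^{<0}=\det L_{\mathcal Y}^{<0}\otimes\det L_{\mathcal Y}^{>0},$$
so the induced orientation is the product of the cotangent orientations.

We apply (II) to the open substack of $M$ where $\operatorname{Ext}^{<0}(I,I)=0$. It contains all the objects and associated gradeds used below.

### 4.2 Two filtrations

Fix an integer $N>0$ and write $\deg=H\cdot c_1$. Define three classes of sheaves on $S$:

- $\mathcal U$ consists of the sheaves whose nonzero torsion-free quotients have positive degree.
- $\mathcal C\subset\mathcal U$ consists of the sheaves of dimension at most one whose pure one-dimensional quotients have $\chi>N\deg$.
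- $\mathcal W=\{E\in\mathcal U:\operatorname{Hom}(\mathcal C,E)=0\}$.

We use the same letters for compactly supported sheaves $E$ on $X$ with $p_*E$ in the given class. The classes $\mathcal U$ and $\mathcal C$ are torsion classes on $S$. They are also torsion classes on $X$, because multiplication by $z$ preserves torsion parts.

A sheaf lies in $\mathcal W$ exactly when its Gieseker Harder–Narasimhan factors have Mukai vectors in
$$\Lambda=\{(r,\beta,s):\ H\beta>0,\ r\ge0,\ \text{and } s\le N\,H\beta\text{ if }r=0\}.$$

The sheaves in $\mathcal W$ with degree at most $d$ and $\mathrm{ch}_2\ge m$ form a bounded family. Indeed, there are at most $d$ stable factors. Each satisfies
$$2r(r+\mathrm{ch}_2)\le\beta^2+2\le d^2/H^2+2.$$
So $\mathrm{ch}_2$ of each factor is bounded above, hence also below. The same inequality then bounds $r$ and $\beta$. Consequently $\mathsf a(\mathcal W)$ is, in each degree, a Laurent series in $q^{-1}$ whose coefficients are polynomials in $\rho$ and the $v^\beta$.

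Let $\mathfrak F$ consist of the framed complexes $I$ with cohomology in degrees $0,1$ such that
$$\mathcal H^0(I)\text{ is torsion-free},\qquad\mathcal H^1(I)\in\mathcal U,\qquad\operatorname{Hom}(\mathcal C[-1],I)=0.$$
Let $\mathfrak P\subset\mathfrak F$ be defined by $\mathcal H^1(I)\in\mathcal C$. These are constructible conditions.

**Lemma 4.1.** For a framed complex $I$, the following are equivalent:

1. $I\in\mathfrak F$.
2. There is a triangle $I'\to I\to E[-1]$ with $I'\in\mathfrak P$ and $E\in\mathcal W$.
3. There is a triangle $E[-1]\to I\to\mathcal O(k)$ with $k\in\mathbb Z$ and $E\in\mathcal W$.

Both triangles are unique up to unique isomorphism.

*Proof.* For (1)⇒(2), let $E$ be the quotient of $\mathcal H^1(I)$ by its $\mathcal C$-torsion. The converse follows from the long exact sequences. Uniqueness follows from $\operatorname{Ext}^{\le0}(I',E[-1])=0$.

For $E\in\mathcal U$ we have $\operatorname{Hom}(E,\mathcal O(k))=0$. Serre duality gives
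$$\operatorname{Ext}^1(E,\mathcal O(k))=\operatorname{Hom}(p_*E,\mathcal O_S)=0.\tag5$$
These vanishings prove (3)⇒(1) and uniqueness in (3).

Now assume (1). The framing gives $\mathcal H^0(I)^{\vee\vee}=\mathcal O(k')$ for some $k'$. Choose a monic polynomial in $z$ annihilating $\mathcal H^1(I)$. Multiplication by it gives a map $\mathcal H^0(I)\to\mathcal O(k)$ that kills the extension class in $\operatorname{Ext}^2(\mathcal H^1(I),\mathcal H^0(I))$. So this map extends to $I$. We obtain $I=[\mathcal O(k)\to E]$, where $E$ is a compactly supported sheaf and the cokernel lies in $\mathcal U$.

Let $E''$ be the quotient of $E$ by its $\mathcal U$-torsion $E'$. On $S$ it is torsion-free, and all its subsheaves have degree at most $0$. Let $J\subset E''$ be the image of $\mathcal O(k)$.

The sheaf $p_*J$ is globally generated by $1,z,z^2,\dots$. It is torsion-free of degree at most $0$, so it is trivial. The quotient $E''/J$ lies in $\mathcal U$ and has degree at most $0$, so it is zero-dimensional. As $p_*J$ is locally free and $p_*E''$ is torsion-free, $E''=J$.

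Thus $E''=\mathcal O_{S\times D}$ for a divisor $D\subset\mathbb A^1$, and $I=[\mathcal O(k-\deg D)\to E']$. Finally, (5) gives $\operatorname{Hom}(\mathcal C,E')=\operatorname{Hom}(\mathcal C[-1],I)=0$. ∎

**Lemma 4.2.** Fix $(\beta,n)$. For $N\gg0$, the part of $\mathfrak P$ of grading $\rho^0q^nv^\beta$ is $P_n(X,\beta)$.

*Proof.* For $I$ in this part, $\mathcal H^0(I)$ is the ideal of a subscheme $Z$ of dimension at most one and degree at most $H\beta$. Moreover
$$n=\chi(\mathcal O_Z)+\chi(\mathcal H^1(I)).$$
The first term is bounded below in terms of $H\beta$. The second exceeds $N$ unless $\mathcal H^1(I)$ is zero-dimensional. So it is zero-dimensional for $N\gg0$.

Then $\operatorname{Ext}^2(\mathcal H^1(I),\mathcal O)=0$, so $I=[\mathcal O\to E]$ with finite cokernel. The sheaf $E$ is pure because $\operatorname{Hom}(\mathcal C,E)=0$. Conversely, stable pairs of class $(\beta,n)$ are bounded, so they satisfy $\operatorname{Hom}(\mathcal C,E)=0$ for $N\gg0$. ∎

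### 4.3 Proof of the first formula of Theorem B

Let $Z_{\mathfrak P}$ be the generating series of $\int_{\mathfrak P}\varphi$, and let $\delta=\sum_{k\in\mathbb Z}\rho^k$. Let $\mathsf a_\pm$ be $\mathsf a(\mathcal W)$ with $\mathsf m^\nu$ replaced by
$$\ell^{\pm\chi}\mathsf m^\nu=\mathbb L^{\pm\chi/2}\rho^rq^{s-r}v^\beta.$$

The index in (II) is $-\chi(\text{quotient},\text{subobject})$. It equals $-\chi(E)$ for the second description in Lemma 4.1, and $\chi(E)$ for the third. Computing $\int_{\mathfrak F}\varphi$ in these two ways, using (II) and (DR), gives
$$Z_{\mathfrak P}\,\mathsf a_-=\delta\,\mathsf a_+ .$$
By the third description, $\mathfrak F$ is of finite type in each grading, and its $q$-exponents are bounded above in each degree. So all these products are defined, and
$$Z_{\mathfrak P}=\delta\cdot(\mathsf a_+/\mathsf a_-)|_{\rho=1}.\tag6$$
With Lemma 4.2, this shows that $Z_X$ has coefficients in $K'$.

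For Harder–Narasimhan factors $E_i,E_j$ on $S$ with $i<j$, we have $\operatorname{Ext}^2(E_j,E_i)=\operatorname{Hom}(E_i,E_j)^*=0$. So extensions contribute $\mathbb L^{\nu_i\cdot\nu_j}$, and $\mathsf a(\mathcal W)$ is a product of series as in Proposition 3.1. Writing $[m]=(\ell^m-\ell^{-m})/(\ell-\ell^{-1})$, we obtain
$$\mathsf E(\mathsf a_+/\mathsf a_-)|_{\rho=1}=\operatorname{Exp}\Big(\ell\sum_{(r,\beta,s)\in\Lambda}[r+s]\,h_{\beta^2/2+1-rs}\,Q^{s-r}v^\beta\Big).$$
The involution $(r,s)\mapsto(-s,-r)$ cancels all terms with $s\le0$. A remaining nonzero term has $\beta^2\ge-2$ and $H\beta>0$, so $\beta$ is effective. Taking the $\rho^0$ coefficient of (6) and letting $N\to\infty$ gives
$$\mathsf E(Z_X)=\operatorname{Exp}\Big(\ell\sum_{\beta>0}\ \sum_{r\ge0,\,s>0}[r+s]\,h_{\beta^2/2+1-rs}\,Q^{s-r}v^\beta\Big).$$

Kronecker's theta function identity reads
$$\sum_{r\ge0,\,s>0}[r+s]Q^{s-r}w^{rs}=\frac Q{(1-\ell Q)(1-\ell^{-1}Q)}\prod_{m\ge1}\frac{(1-w^m)^2(1-\ell^2w^m)(1-\ell^{-2}w^m)}{\prod_{i,j=\pm1}(1-\ell^iQ^jw^m)}.$$
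The Göttsche–Soergel formula [GS] reads
$$\sum_dh_dw^d=\prod_{m\ge1}\frac1{(1-w^m)^{20}(1-\ell^2w^m)(1-\ell^{-2}w^m)(1-\frac xyw^m)(1-\frac yxw^m)}.$$
Their product is (1). Hence $\mathsf E(Z_X)=\operatorname{Exp}(\ell\Phi)$. ∎

## 5. Factorisation along $\mathbb A^1$

Write $\alpha=(\beta,n)$ and $P_\alpha=P_n(X,\beta)$. Let $P_\alpha^0$ be the projective locus of pairs supported set-theoretically on $S\times0$. Every pair is a union of *clusters*, of classes $\alpha_i=(\beta_i,n_i)$, lying over distinct points $z_i\in\mathbb A^1$.

Let $\mathcal N\subset\prod_{i=1}^kP_{\alpha_i}$ be the open set where the supports have disjoint images in $\mathbb A^1$. The union map $\mathsf u:\mathcal N\to P_\alpha$ is étale. The space $P_\alpha$ is stratified by the quotients of
$$\mathcal N^0=\prod P^0_{\alpha_i}\times\operatorname{Conf}_k(\mathbb A^1)\subset\mathcal N$$
by the groups $\Gamma$ permuting equal classes.

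Put $\tilde\varphi=\mathbb L^{n/2}\varphi$. In a chart of dimension $d\equiv n \pmod 2$, this means the complex $\varphi_f\otimes\varepsilon_U$ with the even shift and Tate twist $\mathbb L^{(n-d)/2}$.

**Lemma 5.1.** The d-critical structure $\mathfrak s$ is translation invariant and additive under $\mathsf u$. On $\mathcal N^0$, the complex $\mathsf u^*\tilde\varphi$ is $\Gamma$-equivariantly isomorphic to the pullback of $\boxtimes_i\tilde\varphi|_{P^0_{\alpha_i}}$.

*Proof.* The section $\mathfrak s$ is the image of the Liouville form in $H^{-1}(L_{P_\alpha})$. For a pair $\mathcal O\to E$ with $F=p_*E$, it is the pullback of
$$z\in\operatorname{Hom}(F,F)=H^{-1}(L_{\mathrm{Perf}(S)}|_F).$$
This is additive under direct sums.

Translation adds a multiple of $\mathrm{id}_F$. That class is pulled back along the determinant map to the derived Picard stack. The truncation of the Picard stack is smooth, so the class vanishes on any classical scheme. Thus $\mathfrak s$ is translation invariant. So is the orientation, because $\mathbb A^1$ is contractible.

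It remains to compare orientations equivariantly. The orientation line $o$ is dual to $\det R\Gamma(F)\otimes\det R\mathrm{Hom}(F,F)^{-1}$. Serre duality cancels the cross terms and gives an isomorphism $\iota:\mathsf u^*o\cong\boxtimes o_i$.

Fix a connected component $Z=\prod Z_i$ of $(\prod P^0_{\alpha_i})_{\rm red}$, ordered so that equal $Z_i$ are adjacent. Its stabiliser in $\Gamma$ is generated by adjacent transpositions $(ij)$ with $Z_i=Z_j$. As $Z$ is proper, such a transposition multiplies $\iota$ by a constant. We compute it at a point where the $i$th and $j$th pairs agree. There the transposition acts by $(-1)^{n_i}$ on $\det R\Gamma(F)$, and trivially on $\det R\mathrm{Hom}(F,F)$.

For charts with $\dim U_i\equiv n_i$, the same sign $(-1)^{n_i}$ occurs in $K_{\prod U_i}\cong\boxtimes K_{U_i}$. So these signs cancel in the local systems $\varepsilon$.

Let $\gamma$ be the unit on $\mathcal N_{\rm red}$ comparing the two isomorphisms from $(\mathsf u^*o)^2$ to the virtual canonical bundle $K^{\rm vir}$. On $Z\times\operatorname{Conf}_k$ it has the form $c\prod_{i<j}(z_i-z_j)^{m_{ij}}$.

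To find $m_{ij}$, use the scaling action of $\mathbb G_m$, with standard character $\mathfrak t$. The fibres of $K^{\rm vir}$ are $\det T_x^*\otimes\det(T_x^*\otimes\mathfrak t)$, so its linearisation is compatible with $\mathsf u$. The map $\iota$ is equivariant. The action scales the fibres of $T^*[-1]\mathcal Y$, so $o^2\to K^{\rm vir}$ has weight
$$\pm\operatorname{vdim}\mathcal Y=\pm(\beta^2+n),$$
with a universal sign. For $k=2$ this gives $m_{12}=\pm2\beta_1\beta_2$.

For general $k$, unite the $i$th and $j$th pairs first. This writes $\gamma$ as the two-factor unit times a unit that extends across $z_i=z_j$. Hence $m_{ij}=\pm2\beta_i\beta_j$.

So $\gamma$ has the square root $\sqrt c\prod(z_i-z_j)^{\pm\beta_i\beta_j}$. This is invariant under the stabiliser of $Z$, since each $\beta_i^2$ is even. The local systems $\varepsilon$ therefore match equivariantly. The symmetric Thom–Sebastiani isomorphism finishes the proof. ∎

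Define $A_\beta\in K((q))$ by
$$1+\sum_\alpha\Big(\int_{P^0_\alpha}\varphi\Big)q^nv^\beta=\operatorname{Exp}\Big(\sum_\beta A_\beta v^\beta\Big).$$

**Proposition 5.2.** Let $\theta:\operatorname{Pic}S\to\mathbb C$ be additive, and put $g=\sum_i\theta(\beta_i)z_i^2$ on each stratum. Then
$$1+\sum_\alpha\Big(\int_{P_\alpha}\varphi\,e^g\Big)q^nv^\beta=\operatorname{Exp}\Big(\sum_\beta A_\beta v^\beta\int_{\mathbb A^1}e^{\theta(\beta)z^2}\Big).$$

*Proof.* We have $\varphi\,q^n=\tilde\varphi\,(Q/\ell)^n$, and $Q/\ell$ is a line element. Write $A_\beta=\sum_n[V_{\beta,n}](Q/\ell)^n$ for complexes $V_{\beta,n}$.

Consider the graded complex $\bigoplus V_{\beta,n}\otimes e^{\theta(\beta)z^2}$ on $\mathbb A^1$. By the Künneth formula, the right side is the integral of its symmetric powers over $\bigsqcup_m\operatorname{Sym}^m\mathbb A^1$.

Stratify by the set of distinct points. Since $\theta$ is additive, a point $z$ carrying total class $\alpha$ contributes $\operatorname{Sym}(V)_\alpha\otimes e^{\theta(\beta)z^2}$. By definition, $[\operatorname{Sym}(V)_\alpha]=\int_{P^0_\alpha}\tilde\varphi$. The permutation-equivariant class of a tensor power depends only on the class of the factor. So by Lemma 5.1 the two sides agree stratum by stratum. ∎

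## 6. A degeneration formula

Let $B=\mathbb A^1_\lambda$, with $t\in\mathbb G_m$ acting by $\lambda\mapsto t^{-1}\lambda$. Let $\mathcal P\to B$ be an equivariant quasi-projective scheme with a linearised ample bundle, and write $P_\lambda$ for its fibres. Assume that $\mathcal P$ is the truncation of a derived scheme with a relative $(-1)$-shifted symplectic form $\omega$ satisfying $t^*\omega\simeq t\omega$.

### 6.1 Charts

For a local embedding of $\mathcal P$ in a smooth $B$-scheme $V$, with ideal $\mathcal I$, put
$$\mathcal S=\ker\big(d:\mathcal O_V/\mathcal I^2\to\Omega_{V/B}|_{\mathcal P}\big).$$
This sheaf is independent of the embedding [J2, KKPS].

**Lemma 6.1.** There is a section $\mathfrak s\in H^0(\mathcal S)$ of weight one that restricts to the usual d-critical structure on each fibre. Suppose $V$ has minimal relative dimension at $x\in\mathcal P$, and $W$ lifts $\mathfrak s$. Then $\mathcal P=\operatorname{Crit}(W/B)$ near $x$.

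*Proof.* Embed an invariant affine open subset equivariantly in $V=\mathbb A^m\times B$, and let $\hat V$ be the completion along it. Under the comparison of derived and infinitesimal de Rham cohomology [Bh], $\omega$ gives a class in the first cohomology of
$$\hat{\mathcal I}^2\to\hat{\mathcal I}\,\Omega^1_{\hat V/B}\to\Omega^2_{\hat V/B}\to\cdots.$$
By reductivity it has a representative $\eta$ of weight one.

Over $\mathbb C$, a closed one-form with coefficients in $\hat{\mathcal I}$ has a unique primitive vanishing on the reduced subscheme. This is how the usual d-critical structure is defined [BBJ, §§5–6]. We reduce to that case.

Lift $\eta$ to an absolute form $\eta'\in\hat{\mathcal I}\Omega^1_{\hat V}$ of weight one. With $\mathrm{Eu}$ the Euler vector field, put
$$\tilde\eta=\lambda\eta'+(\iota_{\rm Eu}\eta')\,d\lambda.$$
This form is invariant and killed by $\iota_{\rm Eu}$, so $\iota_{\rm Eu}d\tilde\eta=0$. Relative closedness says $d\lambda\wedge d\tilde\eta=0$. Contracting with $\mathrm{Eu}$ gives $\lambda\,d\tilde\eta=0$.

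Hence $\tilde\eta=dG$, with $G$ invariant and zero on $\mathcal P_{\rm red}$. On $\lambda=0$ the function $G$ is locally constant, hence zero. So $G=\lambda W$, where $W$ has weight one and $d_{V/B}W=\eta$. Put $\mathfrak s=W\bmod\mathcal I^2$.

To compare two choices, use the product embedding. After a correction in $\hat{\mathcal I}^2$, the two functions $W$ differ by a relatively constant function $k$ of weight one. Then $\lambda k$ is invariant and relatively constant, so it is locally constant. It vanishes on $\mathcal P_{\rm red}$, so $k=0$. Thus $\mathfrak s$ is globally defined.

The function $W$ vanishes on every reduced fibre. For $\lambda=0$ this follows from Euler's identity. So $\mathfrak s$ has the stated restrictions.

Finally, in a minimal embedding the derived scheme is locally the zero locus of functions $\sigma_i$ with $d_{V/B}\sigma_i(x)=0$. Modulo $\mathfrak m_x\mathcal I$ we have $\partial_jW=\sum_ic_{ij}\sigma_i$, where $(c_{ij})$ is the pairing of obstructions with tangents given by $\omega$. This matrix is invertible. By Nakayama's lemma the $\partial_jW$ generate $\mathcal I$. ∎

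A *chart* is a pair $(V,W)$ in which $W$ lifts $\mathfrak s$ and $\operatorname{Crit}(W/B)$ is the given open subset of $\mathcal P$. Choosing homogeneous equations and lifts, we get an affine equivariant minimal chart at each fixed point, with $W$ of weight one. The functions $\partial_\lambda W|_{P_0}$ are independent of all choices. They glue to a function $g$ of weight two on $P_0$.

We need Joyce's comparison of charts [J2] over $B$, so we recall the argument. We work Zariski-locally on $\mathcal P$ and allow étale neighbourhoods of $\mathcal P$ in the charts.

*Any two charts are connected by embeddings of charts.* Pass to minimal subcharts. Lifting the same coordinates to both, we may assume that they have the same $V$. Then $W'-W=\sum_{i=1}^m r_ir_i'$ with $r_i,r_i'\in\mathcal I$. Both charts embed in $(V\times\mathbb A^{2m},W+\sum u_iu_i')$, as the zero section and as the graph of $(r,r')$.

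*Every embedding $(V,W)\subset(V',W')$ has the form $W'=W+\sum c_iu_i^2$, with $c_i$ units on $V$.* Expand $W'$ in normal coordinates $u_i$. The coefficients of the linear terms lie in $(\partial_jW)$, so a change of retraction to $V$ removes them. The remainder $\sum q_{ij}u_iu_j$ is nondegenerate along $\mathcal P$, because the critical schemes agree. Diagonalise it. Then absorb into $u_i$ the square root of $q_{ii}/(q_{ii}|_V)$ that equals $1$ on $V$.

These comparisons glue the bundles $K_{V/B}^{2}$ to a line bundle $K^{\rm vir}$ on $\mathcal P_{\rm red}$. The cocycle condition can be checked on fibres, where it is Joyce's. A square root of $K^{\rm vir}$ gives sign local systems satisfying
$$\varepsilon_{V'}=\varepsilon_V\otimes\mathcal K_{\prod c_i}.\tag7$$

### 6.2 The formula

Let $\mathcal P^-$ be the set of points having a limit as $t\to\infty$.

**Theorem 6.2.** Assume the following.

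1. Every point of $P_0$ has a limit as $t\to0$. The set $\mathcal P^-$ is closed, is proper over $B$, and contains $\mathcal P\setminus P_0$.
2. There is an integer $n$ with $\dim T_xP_0\equiv n\pmod2$ at all fixed points $x$.
3. In a chart near any $x\in P_0\setminus\mathcal P^-$, there is a local holomorphic vector field $\zeta$, vertical over $B$, with $\zeta(W)=\lambda$.

Then every orientation of $P_0$ extends over $\mathcal P$, uniquely up to isomorphism, and
$$\int_{P_1}\varphi=\int_{P_0}\varphi\,e^g.$$

*Proof.* By properness and equivariance, $H^*(\mathcal P^-,\mathbb Z/2)=H^*(\mathcal P^-\cap P_0,\mathbb Z/2)$. Mayer–Vietoris then gives $H^*(\mathcal P,\mathbb Z/2)=H^*(P_0,\mathbb Z/2)$. Square roots of $K^{\rm vir}$ form a $\mathbb Z/2$-gerbe, so the first claim follows.

Introduce a variable $\mu$ of weight one. For a chart of relative dimension $d$, put
$$\tau=\lambda\mu,\qquad h=\frac W{\lambda\mu^2},\qquad\Psi_V=\mathbb L^{-d/2}\,\psi_\tau\big(e^h\,\mathcal K_\lambda^{\otimes(d-n)}\big).$$
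This is a class on $\{\tau=0\}\subset V\times\mathbb A^1_\mu$. In the equivariant minimal charts at fixed points, $\tau$ and $h$ are invariant, and the Kummer factor is trivial by assumption 2.

*Step 1: stationary phase.* Suppose that near a point $y$ of $\{\tau=0\}$ there is a vector field $\zeta$ with
$$\zeta|_y=0,\qquad\zeta(\tau)=0,\qquad\zeta(h)=1,$$
whose flow preserves the domain of $h$. Since $\zeta$ vanishes at $y$, its flow exists for any bounded time on a small enough neighbourhood of $y$. The flow fixes $y$, preserves $\tau$ and translates $h$.

So the nearby cycle complex is constant on $\{y\}\times\mathbb A^1_a$. If this holds at all points of a constructible set, the complex is a pullback after stratifying that set. Its class there is therefore zero.

Off $\mathcal P$, choose a vertical $\zeta_0$ with $\zeta_0(W)=1$ and take $\zeta=\lambda\mu^2\zeta_0$. On $(P_0\setminus\mathcal P^-)\times\{\mu=0\}$, multiply the field of assumption 3 by $\mu^2$. Thus $\Psi_V$ vanishes off $\mathcal P\times\mathbb A^1_\mu$, and also on $(P_0\setminus\mathcal P^-)\times0$.

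*Step 2: gluing.* Let $V'=V\times\mathbb A^1_u$ and $W'=W+cu^2$. Extend by zero to $u\in\mathbb P^1$. The field $\lambda\mu^2(2cu)^{-1}\partial_u$ is regular for $u\ne0$ and vanishes along $u=\infty$. By Step 1, only $u=0$ contributes to the nearby cycles.

Nearby cycles commute with proper pushforward along $\mathbb P^1$. So (2) gives $\Psi_{V'}|_{u=0}=\mathcal K_c\Psi_V$. By (7) and the comparison of charts, the classes $\varepsilon_V\Psi_V$ glue to a class $\Psi$ on
$$(\mathcal P\times0)\cup(P_0\times\mathbb A^1_\mu).$$

*Step 3: the two open branches.* By assumption 1, the equivariant charts at fixed points cover $\mathcal P$. We compute in these charts.

On $\{\lambda\ne0\}$ the action identifies everything with the product of $\mathbb G_m$ and the slice $\lambda=1$. On this slice, $\tau=\mu$ and $h=W|_{\lambda=1}/\mu^2$. By (3),
$$\int_{(\mathcal P\setminus P_0)\times0}\Psi=(\mathbb L-1)\int_{P_1}\varphi.\tag8$$

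On $\{\mu\neq0\}$ use the slice $\mu=1$, where $\tau=\lambda$ and $h=W/\lambda$. On an étale neighbourhood of $V_0$ that is étale over $V_0\times B$, write $W=f+\lambda\tilde g$ with $f=W|_{V_0}$. Then $h=f/\lambda+\tilde g$, where $\tilde g$ is regular and restricts to $g$. Translation of $a$ by $\tilde g$ commutes with nearby cycles. Hence
$$\int_{P_0\times\mathbb G_m}\Psi=(\mathbb L-1)\int_{P_0}\varphi\,e^g.\tag9$$

*Step 4: hyperbolic localisation.* Take an equivariant chart and put $Y=V\times\mathbb A^1_\mu\times\mathbb A^1_a$, with trivial action on $a$. Let $e^\pm:Y^\pm\to Y$ be the attracting and repelling sets, with projections $\pi^\pm$ to the fixed locus. Braden's theorem [Br] states that
$$\pi^\pm_!e^{\pm*}\cong\pi^\mp_*e^{\mp!}$$
on equivariant complexes.

We claim that these functors kill the complex $\psi_\tau(e^h)$. This is an instance of the compatibility proved in [Ri], and here is a direct argument. Let $j$ be the inclusion of $\{\tau\ne0\}$. Both $Y^\pm$ lie in $\{\tau=0\}$. So for any equivariant complex $\mathcal G$ on $\{\tau\neq0\}$, the left description kills $j_!\mathcal G$ and the right description kills $j_*\mathcal G$. Hence the functors kill $(j_*\mathcal G)|_{\tau=0}$.

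Take $\mathcal G=e^h\otimes\tau^*\mathcal L$, with $\mathcal L$ any rank one complex local system on $\mathbb G_m$. The restrictions $(j_*\mathcal G)|_{\tau=0}$ are then the fibres of $(\text{monodromy}-c)$ on $\psi_\tau(e^h)$, for all $c\in\mathbb C^*$. So monodromy has no eigenvalue on the stalks of $\pi^\pm_!e^{\pm*}\psi_\tau(e^h)$. This proves the claim.

*Step 5: summation.* Partition $\mathcal P^{\mathbb G_m}$ into locally closed pieces, each inside an equivariant chart. The attracting and repelling sets of a piece in $\mathcal P$ lie in the same chart. The action retracts them onto the piece, so on them $\varepsilon_V$ is pulled back from the piece.

By Steps 1 and 4, the integral of $\Psi$ over the attracting or repelling set of each piece in $\mathcal P\times\mathbb A^1_\mu$ is zero. Summing over the pieces and using assumption 1 gives
$$\int_{P_0\times\mathbb A^1_\mu}\Psi=0=\int_{\mathcal P^-\times0}\Psi.$$
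By Step 1, the integrals over $P_0\times0$ and $(P_0\cap\mathcal P^-)\times0$ agree. Subtracting them shows that (8) equals (9). Now cancel $\mathbb L-1$. ∎

## 7. Proof of Theorem A

**The family.** Choose a smooth projective compactification $\overline T$ and put $\overline{\mathcal T}=\operatorname{Bl}_{S\times0}(\overline T\times B)$. It contains, as an open subset, the deformation $\mathcal T$ of $T$ to the normal bundle $X$ of $S$.

The action on $B$ lifts to $\overline{\mathcal T}$ and scales $z$ on $X$ with weight one. The form $\Omega/\lambda$ is a relative volume form of weight one on $\mathcal T$. On $X$ it is $\sigma\wedge dz$, for a symplectic form $\sigma$ on $S$.

Let $\mathcal P$ parametrise stable pairs on the fibres of $\mathcal T\to B$ whose support maps to $S\subset T$, with class $(\beta,n)$. By $(\star)$, this is open in the relative moduli space. We have $P_0=P_n(X,\beta)$ and $P_1=P_n(T,\beta)$.

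The locus $\mathcal P^-$ consists of the pairs supported on the strict transform of $S\times B$. It is proper over $B$. The support map from $P_0$ to a symmetric power of $\mathbb A^1$ is also proper. This gives assumption 1 of Theorem 6.2.

**The symplectic form.** As in [PT1, §2], $\mathcal P$ is the truncation of a derived moduli space of complexes $I$ with trivial determinant. It carries the standard form $\omega=\int\mathrm{ch}_2(I)\wedge\Omega/\lambda$ of [PTVV].

The poles of $\Omega/\lambda$ cause no difficulty. Its polar divisor $D$ is disjoint from $\mathcal T$, and near $D$ the determinant trivialises $I$. So $I$ descends to the $\mathcal O$-compact stack $\overline{\mathcal T}\sqcup_DB$. The integration of [PTVV, §2.1] applies there, using the functional $R\Gamma(\mathcal O(-D))\to\mathcal O_B[-3]$ defined by $\Omega/\lambda$.

The underlying two-form is the Serre pairing on $R\mathrm{Hom}(I,I)_0[1]$. It is nondegenerate because $R\mathcal Hom(I,I)_0$ has proper support in $\mathcal T$. It has weight one by construction. On $P_1$ it defines the d-critical structure used in $Z_T$.

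On $P_0$ we must check that it gives the cotangent structure of §4. A potential of weight one satisfies $f=\iota_{\rm Eu}df$. So $\mathfrak s|_{P_0}$ is the image of the one-form $\iota_{\rm Eu}\omega$.

In the description (4), the tangent complex is $R\mathrm{Hom}(I,I(-1))[1]$. Up to sign, $\mathrm{Eu}$ is the composite
$$I\to p^*A_0(-1)[1]\xrightarrow{\ \xi\ }p^*A_1(-1)[1]\to I(-1)[1].$$
By cyclicity of the trace and duality along $\mathbb P^1$, its Serre pairing with a tangent vector $\eta$ is $\pm\int_S\operatorname{tr}(\xi\circ Rp_*\eta)\wedge\sigma$. This is the Liouville form. The two d-critical structures therefore agree up to a nonzero normalising constant, which we absorb by rescaling $z$.

**Parity.** At a fixed point $x$, the virtual tangent space has two expressions:
$$T_xP_0-\mathfrak t\,T_x^*P_0=T_{\mathcal Y}-\mathfrak t\,T_{\mathcal Y}^*.$$
Evaluating characters at $-1\in\mathbb G_m$ gives
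$$\dim T_xP_0\equiv\operatorname{rk}T_{\mathcal Y}=\beta^2+n\equiv n\pmod2.$$
This is assumption 2.

**The function $g$.** Let $\kappa\in H^1(T_S)$ be the Kodaira–Spencer class of $T$. That of $\mathcal T$ at $\lambda=0$ is $z\kappa$. In a minimal chart at $x\in P_0$,
$$d_{V/B}W=df+\lambda\,d(\partial_\lambda W|_{\lambda=0})+O(\lambda^2).$$
Thus $dg_x\in T_x^*P_0$ is the obstruction to deforming $x$ to first order in $\lambda$, paired with tangent vectors by $\omega$. By [HT], this obstruction is $z\kappa\lrcorner\operatorname{At}(I)$.

Let $\zeta_i$ be the local vector field on $P_0$ that translates the $i$th cluster. It is given by $\partial_z\lrcorner\operatorname{At}(I)$ near that cluster, and by zero near the others.

The trace of a product of two contractions of $\operatorname{At}(I)$ is the corresponding contraction of $\mathrm{ch}_2(I)$ [BF]. With supports, $\mathrm{ch}_2(I)$ is minus the class of the support cycle. Hence
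$$\zeta_i(g)(x)=2\theta(\beta_i)z_i,\qquad\theta(\beta)=c\int_\beta\kappa\lrcorner\sigma,\tag{10}$$
for a universal constant $c\neq0$. Condition $(\star)$ says that $\theta(\beta_i)\ne0$.

On the strata of §5, $g$ is locally constant along the proper factors $P^0_{\alpha_i}$, and it has weight two. So (10) gives $g=\sum\theta(\beta_i)z_i^2$.

**Assumption 3.** Let $x\in P_0\setminus\mathcal P^-$, and choose a cluster with $z_i\neq0$. Lift $\zeta_i$ to a vector field $\zeta$ on $V_0$. By Lemma 5.1, $\zeta_i$ preserves $\mathfrak s$, so $\zeta(f)$ lies in the square of the ideal of $P_0$.

Write $\zeta(f)=\sum r_j\partial_jf$, with $r_j$ vanishing on $P_0$. Subtracting $\sum r_j\partial_j$ from $\zeta$, we may assume $\zeta(f)=0$. Extend $\zeta$ vertically to $V$. Then $\zeta(W)=\lambda b$, where $b(x)=\zeta_i(g)(x)\ne0$ by (10). The field $\zeta/b$ is as required.

**Conclusion.** Theorem 6.2, Proposition 5.2 and (2) give
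$$Z_T=\operatorname{Exp}\Big(\mathbb L^{1/2}\sum A_\beta v^\beta\Big).$$
Proposition 5.2 with $\theta=0$ gives
$$Z_X=\operatorname{Exp}\Big(\mathbb L\sum A_\beta v^\beta\Big).$$
This proves Theorem A.

By §4.3, it follows that $Z_T$ has coefficients in $K'$, and
$$\mathsf E(Z_T)=\operatorname{Exp}(-\ell^{-1}\cdot\ell\Phi)=\operatorname{Exp}(-\Phi).$$
This completes the proof of Theorem B. ∎

## 8. The corollaries

*Proof of Corollary C.* The virtual Poincaré polynomial of [KKP] is the specialisation $x=y=\ell=-u$. By Theorem B, the $v^\beta$-coefficient of $\log\mathsf E(Z_T)$ is
$$-\sum_{d\mid\beta}\frac1d\,\mathsf p_d\big(\Phi_{\beta^2/2d^2+1}\big).$$
It depends only on the square and divisibility of $\beta$. This proves Conjectures A and B.

Under the specialisation, the infinite product in (1) becomes
$$\prod_{m\ge1}(1-w^m)^{-20}\prod_{i,j=\pm1}(1-u^iq^jw^m)^{-1}.$$
This is the series defining the refined invariants $\mathsf R^h_{j_L,j_R}$ of [KKP, §5], whose variable $y$ is our $q$. These invariants vanish unless $2j_L+2j_R$ is even. Minus the prefactor in (1) becomes
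$$\frac q{(1-uq)(1-u^{-1}q)}=\sum_{m\ge1}\sum_{j=0}^{m-1}u^{-m+1+2j}q^m.$$
So every monomial $u^aq^b$ in $-\Phi_h$ has $a+b$ odd. Such a monomial equals $-\ell^aQ^b$, and therefore $\operatorname{Exp}(u^aq^bv^\beta)=1+u^aq^bv^\beta$. Thus $\operatorname{Exp}(-\Phi)$ becomes
$$\prod_\beta\ \prod_{j_L,j_R}\ \prod_{m_L=-j_L}^{j_L}\ \prod_{m_R=-j_R}^{j_R}\ \prod_{m\ge1}\prod_{j=0}^{m-1}\big(1+u^{-m+1+2j-2m_R}q^{m-2m_L}v^\beta\big)^{\mathsf R^{\beta^2/2+1}_{j_L,j_R}}.$$
The factors indexed by multiples of a primitive class form exactly the product in Conjecture C. ∎

*Proof of Corollary D.* Thomas [Th] proves that the $q^nv^\beta$-coefficient of $\mathsf Z^{\rm red}(t)$ is
$$\sum_{d\mid(\beta,n)}(-1)^{n-n/d}\,\frac{t^{1/2}-t^{-1/2}}{t^{d/2}-t^{-d/2}}\,P^{\,\beta^2/2d^2+1}_{n/d}(t^d).$$
His product formula for the $P^h_n$ says that $\sum_nP^h_n(t)q^n=-\Phi_h$ at $(x,y,\ell)=(t,1,t^{1/2})$. The sign $(-1)^{n-n/d}$ is the one produced by $\mathsf p_d(Q)=Q^d$. Substituting $\Phi=t^{-1/2}\operatorname{Log}Z_X(t)$ from Theorem B gives the claim. ∎
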